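\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ca}{\mathcal A}
\newcommand{\cn}{\mathcal N}
\newcommand{\cg}{\mathcal G}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Large magnetic potentials]
{Strichartz estimates for the magnetic Schr\"odinger equation with
large time dependent potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove all global Strichartz estimates, including the double endpoint, for
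the Schr\"odinger equation with a real, time dependent vector potential of
arbitrary size. The hypothesis is a scale invariant condition on the integrals
of the potential along lines, and its range of exponents is optimal. In
particular, Stefanov's theorem for small potentials holds without smallness and
with only one of its four norms.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long time behavior of solutions of
\begin{equation}\label{eq:1}
\left|
\begin{array}{l}
\p_t u-i\De u+A\cdot\nabla u+Vu=F,\qquad (t,x)\in\R^+\times\R^n,\\
u(0,x)=f(x).
\end{array}\right.
\end{equation}
Here $n\ge2$, the vector potential $A(t,x)$ is real-valued, and $V(t,x)$ may be
complex. The choice $V=\frac12\dv A+\frac i4|A|^2$ gives the magnetic
Schr\"odinger equation $\p_tu-i(\nabla+\frac i2A)^2u=F$. Call $(q,r)$
\emph{admissible} if $2\le q\le\infty$, $2\le r<\infty$ and $2/q+n/r=n/2$. We
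are interested in the global estimates
\begin{equation}\label{eq:str}
\|u\|_{L^qL^r}\le C\big(\|f\|_{L^2}+\|F\|_{L^{\tilde q'}L^{\tilde r'}}\big),
\qquad (q,r),\ (\tilde q,\tilde r)\ \text{admissible}.
\end{equation}

For $A=V=0$, the full range of \eqref{eq:str} is due to Keel and Tao
\cite{KT}. For $A=0$, D'Ancona, Pierfelice and Visciglia \cite{DPV} showed that
\eqref{eq:str} holds for $V\in L^\al L^\rho$ of any size if
$2/\al+n/\rho=2$ and $\al<\infty$, and that these conditions are optimal. We
prove a magnetic counterpart of this result.

The term $A\cdot\nabla u$ loses a derivative, and its effect on a fast wave is
measured by the integrals of $A$ along lines. This is familiar from the $L^2$
theory of Mizohata \cite{Mi} and Doi \cite{Doi}, and from the work of
Barcel\'o, Ruiz and Vega \cite{BRV} on radial weights. The result closest to
ours is that of Stefanov \cite[Theorem 1]{St}. By a parametrix construction he
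obtained \eqref{eq:str} for $V=0$ and $F\in L^1L^2$, assuming that $A$ is
\emph{small} in an intersection $Y_0\cap Y_1\cap Y_2\cap Y_3$ of four scale
invariant spaces.

Most later global results assume decay of $A$ away from a fixed point.
Georgiev, Stefanov and Tarulli \cite{GST} treated small time dependent
potentials of this kind for $n\ge3$. Marzuola, Metcalfe and Tataru \cite{MMT}
allowed large time dependent coefficients, at the price of a localized norm of
$u$ on the right side. For large \emph{time independent} potentials see
\cite{EGS,MMT,DFVV,BK}. Large time dependent potentials have also been studied
on bounded time intervals \cite{Ya,BT,FW}. We know of no earlier proof of the
global estimates \eqref{eq:str} for a scale invariant class of large time
dependent vector potentials.

\subsection{Strichartz estimates for large vector potentials}
For a unit vector $\theta$ and $1\le p\le\infty$, let
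$$
\|g\|_{X^p_\theta}=\Big\|\int_\R|g(y+s\theta)|\,ds\Big\|_{L^p(\theta^\perp,dy)}.
$$
Consider decompositions $A=\sum_{k\in\Z}A_k$ in which $A_k$ is real-valued and
has spatial Fourier support in $\{|\xi|\le2^{k+1}\}$. The Littlewood--Paley
decomposition $A_k=P_kA$ is one example. Put
$I_{k,j}=[j2^{-2k},(j+1)2^{-2k})$ and
$$
A^*_{k,j}(x)=\esssup_{t\in I_{k,j}}|A_k(t,x)|,\qquad
a_{k,j}(\theta)=2^{k(n-1)/p}\|A^*_{k,j}\|_{X^p_\theta}.
$$
Taking the infimum over all decompositions, define
$$
\|A\|_{Z^{\al,p}}=\inf\sum_k\big\|\sup_\theta a_{k,j}(\theta)\big\|_{\ell^\al_j},
\qquad
\|A\|_{Y^{\al,p}}=\inf\sum_k\sup_\theta\big\|a_{k,j}(\theta)\big\|_{\ell^\al_j}.
$$
The second norm is the smaller one. Both are invariant under spatial
translations and under $A\to\la A(\la^2t,\la x)$ for dyadic $\la$, and neither
involves a time derivative. The relevant exponents are
\begin{equation}\label{eq:range}
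1\le\al<\infty,\qquad 1\le p\le\infty,\qquad \frac2\al+\frac{n-1}p\ge2 .
\end{equation}

\begin{theorem}\label{th:1}
Let $n\ge2$, assume \eqref{eq:range}, and define $\rho$ by $2/\al+n/\rho=2$.
Let $M<\infty$ be arbitrary, let $\|V\|_{L^\al L^\rho}\le M$, and let $A$ be
real-valued with either
\begin{itemize}
\item[(i)] $\|A\|_{Z^{\al,p}}\le M$, or
\item[(ii)] $\al=1$, $p<\infty$ and $\|A\|_{Y^{1,p}}\le M$.
\end{itemize}
Let $(q,r)$ and $(\tilde q,\tilde r)$ be admissible. Then for $f\in L^2$ and
$F\in L^{\tilde q'}L^{\tilde r'}$, equation \eqref{eq:1} has a global solution
$u\in C([0,\infty);L^2)$, and
\begin{equation}\label{eq:main}
\|u\|_{L^qL^r}+\Big(\sum_k\|P_ku\|^2_{L^qL^r}\Big)^{1/2}
\le C\big(\|f\|_{L^2}+\|F\|_{L^{\tilde q'}L^{\tilde r'}}\big),
\end{equation}
where $C=C(n,\al,p,q,\tilde q,M)$. The solution is unique in the class
\eqref{eq:class} below, which contains all Schwartz functions. If $\al=1$, it
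is unique in $C([0,\infty);L^2)$.
\end{theorem}

{\bf Remarks.}
\begin{itemize}
\item The hypotheses imply $\dv A,|A|^2\in L^\al L^\rho$, by
\eqref{eq:lebesgue} below. So the theorem applies to the magnetic Laplacian.
\item The proof also covers \emph{small} potentials in $Y^{\al,p}$ in the
whole range \eqref{eq:range}, even complex-valued ones.
\end{itemize}

\subsection{Some corollaries}
Suppose, as in \cite{St}, that $A=\sum_kP_kA$ is real-valued, and write
$\mathbf a_k=2^{2k}|P_kA|+|\p_tP_kA|$.

\begin{corollary}\label{cor:1}
The conclusions of Theorem \ref{th:1} hold if
\begin{equation}\label{eq:cor1}
\sum_k2^{k(n-1)/p}\sup_\theta\|\mathbf a_k\|_{L^1_tX^p_\theta}<\infty
\end{equation}
for some $p<\infty$ (with $\al=1$), or if, for some $(\al,p)$ satisfying
\eqref{eq:range},
\begin{equation}\label{eq:cor2}
\sum_k2^{k((n-1)/p-2/\al')}
\big\|\sup_\theta\|\mathbf a_k(t)\|_{X^p_\theta}\big\|_{L^\al_t}<\infty .
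\end{equation}
\end{corollary}

Indeed, for $A_k=P_kA$ we have $A^*_{k,j}\le\int_{I_{k,j}}\mathbf a_k\,dt$, and
the inequalities of Minkowski and H\"older apply.

For $p=2$, the sum in \eqref{eq:cor1} is, up to a constant, Stefanov's norm
$\|A\|_{Y_3}$. Thus \emph{the conclusions of \cite[Theorem 1]{St} hold as soon
as $\|A\|_{Y_3}<\infty$}, and they extend to all dual Strichartz norms of $F$.
For $(\al,p)=(1,\infty)$, condition \eqref{eq:cor2} reads
$$
\sum_k\int\ \sup_{\text{lines }\ell}\ \int_\ell
\big(2^{2k}|P_kA|+|\p_tP_kA|\big)\,ds\,dt<\infty .
$$

Applying Theorem \ref{th:1} to $1_{[0,T]}(t)A(x)$ gives the following. The case
$\al=p=1$ removes the smallness from \cite[Corollary 2]{St}.

\begin{corollary}
Assume \eqref{eq:range}. If $V=0$, $A=A(x)$ and
$$
\sum_k(1+2^{2k/\al})2^{k(n-1)/p}\sup_\theta\|P_kA\|_{X^p_\theta}<\infty,
$$
then \eqref{eq:main} holds on every bounded time interval.
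\end{corollary}

\subsection{Sharpness}
Let $\mathcal L=\p_t-i\De+A\cdot\nabla$. Call $A$ \emph{bad} if, for every
admissible $(q,r)\ne(\infty,2)$, the ratio
$\|\psi\|_{L^qL^r}/\|\mathcal L\psi\|_{L^1L^2}$ is unbounded on Schwartz
functions $\psi$ supported in $t>0$.

\begin{theorem}\label{th:2}
Let $n\ge2$ and $\ve>0$. For each of the following properties there is a
smooth, real-valued, bad potential $A$ which has that property and has spatial
Fourier support in $\{1\le|\xi|\le3\}$.
\begin{itemize}
\item[(a)] $\|A\|_{Z^{\al,p}}<\ve$, for a given $(\al,p)$ with
$2/\al+(n-1)/p<2$.
\item[(b)] $A\in Z^{\infty,p}$ for all $p$, $A\in L^1L^2$, and
$A,\p_tA\in L^\infty L^1$. If $n=2,3$, these norms are less than $\ve$.
\item[(c)] $\|\p^\gamma_{t,x}A\|_{L^\beta L^\sigma}<\ve$ for all
$|\gamma|\le1/\ve$, $1\le\beta\le\infty$ and $\sigma\ge1+\ve$.
\item[(d)] $\|A\|_{L^\beta L^1}<\ve$ for all $1\le\beta\le\infty$.
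\end{itemize}
\end{theorem}

By (a) and (b), \emph{the Strichartz estimates hold for all real potentials in
$Z^{\al,p}$ if and only if \eqref{eq:range} holds}. By Bernstein's inequality,
the potential in (b) lies in $Y_0\cap Y_1\cap Y_2$. So finiteness of $Y_3$
suffices, while finiteness of Stefanov's other three norms does not. By (c), no
Besov norm based on $L^\sigma_x$ with $\sigma>1$ suffices. By (d), the term
$\p_tP_kA$ cannot be dropped from Corollary \ref{cor:1}.

The example in (a) uses the freedom in the choice of the decomposition. We do
not claim that \eqref{eq:range} is necessary under the stronger hypothesis
\eqref{eq:cor2}. We also leave open the case of small potentials in
$Z^{\infty,p}$ with $p\le(n-1)/2$, $n\ge4$, and that of large potentials in
$Y^{\al,p}$ outside (ii).

We use no parametrix. Following Kato's method of smooth perturbations
\cite{Ka} (see also \cite{RS}), we factor the first order term through weighted
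$L^2$ spaces. These are analyzed on frequency cubes, with square sums of $V^2$
norms as in Herr, Tataru and Tzvetkov \cite{HTT}. Large potentials are handled
by an energy estimate with a line integral as multiplier, an idea which goes
back to \cite{Doi}. The point is that a real potential of frequency $2^m$ moves
little mass between cubes of side $\nu\gg2^m$, however large it is. This makes
the interaction between the scales of $A$ triangular.

The paper is organized as follows. Section \ref{sec:2} introduces the weights.
Section \ref{sec:3} reduces Theorem \ref{th:1} to two propositions, which are
proved in Sections \ref{sec:4} and \ref{sec:5}. Section \ref{sec:6} contains
the counterexamples, and the Appendix contains the proofs of three technical
lemmas.

\section{Preliminaries}\label{sec:2}

We write $\|\cdot\|_2$ for the norm of $L^2(\R^n)$, and $\|\cdot\|$ for
space-time $L^2$ norms and for operator norms between such spaces. Also
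$\|u\|_w^2=\int w|u|^2dx$. Implicit constants depend only on $n$ and the
exponents. Time runs over $\R$, and
$$
\Ga F(t)=\int_{-\infty}^te^{i(t-s)\De}F(s)\,ds .
$$

\subsection{Littlewood--Paley projections and weights}
The projection $P_k$ has a smooth radial symbol supported in
$2^{k-1}\le|\xi|\le2^{k+1}$. Put
$\|u\|_{\ell^2L^qL^r}=(\sum_k\|P_ku\|_{L^qL^r}^2)^{1/2}$. For admissible
$(q,r)$, the Littlewood--Paley and Minkowski inequalities give
\begin{equation}\label{eq:LP}
\|u\|_{L^qL^r}\lesssim\|u\|_{\ell^2L^qL^r},\qquad
\|G\|_{\ell^2L^{q'}L^{r'}}\lesssim\|G\|_{L^{q'}L^{r'}} .
\end{equation}

Assume \eqref{eq:range} and fix a decomposition of $A$. In what follows
$A^*_{k,j}$ may be any majorant of $|A_k|$ on $I_{k,j}$. Let
$\omega(x)=\jb x^{-4n}$ and
$$
w_{k,j}=\big(2^{kn}\omega(2^k\cdot)\big)*A^*_{k,j},\qquad
w_k(t,x)=w_{k,j}(x)\quad\text{for }t\in I_{k,j}.
$$
The \emph{size} $M_k$ of the weight $w_k$ is
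$\|\sup_\theta a_{k,j}(\theta)\|_{\ell^\al_j}$ in case (i) and
$\sup_\theta\|a_{k,j}(\theta)\|_{\ell^\al_j}$ in case (ii). After doubling $M$,
we may assume $\sum_kM_k\le M$.

Call $w>0$ \emph{$\mu$-tempered} if $w(x+y)\lesssim\jb{\mu y}^{4n}w(x)$. Both
$w_{k,j}$ and $1/w_{k,j}$ are $2^k$-tempered, unless $w_{k,j}\equiv0$. In that
case the interval $I_{k,j}$ contributes nothing and is ignored. By the Fourier
support of $A_k$,
\begin{equation}\label{eq:dom}
|A_k|+2^{-k}|\nabla A_k|+2^{-k}|\nabla w_k|\lesssim w_k .
\end{equation}
For every $\theta$ and every $\sigma\ge p$ we have
\begin{equation}\label{eq:bern}
2^{k\frac{n-1}p}\|w_{k,j}\|_{X^p_\theta}+\sup_x\int w_{k,j}(x+s\theta)\,ds
+2^{k(\frac n\sigma-1)}\|w_{k,j}\|_{L^\sigma}\lesssim a_{k,j}(\theta).
\end{equation}
To see this, rescale to $k=0$. The first term is bounded by Minkowski's
inequality. For the others, note that a $1$-tempered function is bounded by its
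local averages. In particular $w(x)\lesssim\int_{-1}^1w(x+s\theta)\,ds$, so
$\|w\|_{L^p}\lesssim\|w\|_{X^p_\theta}$ by Young's inequality.

Since $\rho\ge p$ by \eqref{eq:range}, it follows that
\begin{equation}\label{eq:lebesgue}
\|2^kw_k\|_{L^\al L^\rho}+\|w_k\|_{L^{2\al}L^{2\rho}}\lesssim M_k .
\end{equation}
Hence $\nabla A\in L^\al L^\rho$ and $A\in L^{2\al}L^{2\rho}$. Note that the
pair $(2\al',2\rho')$ is admissible.

\subsection{Frequency cubes}
Fix a real $\chi\in C_0^\infty((-1,1)^n)$ with
$\sum_{\xi\in\Z^n}\chi(\cdot-\xi)^2=1$. For dyadic $\nu$ and $\xi\in\nu\Z^n$,
let $Q_\xi$ be the multiplier with symbol $\chi((\cdot-\xi)/\nu)$. Let
$\tilde Q_\xi$ be a slightly wider one with $\tilde Q_\xi Q_\xi=Q_\xi$. Define
$$
\La_k=(2^{2k}-\De)^{1/4},\qquad S_k=w_k^{1/2}\La_k,\qquad
\ca_k=A_k\cdot\nabla+\tfrac12\dv A_k .
$$
The next two lemmas are proved in the Appendix.

\begin{lemma}\label{le:1}
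Let $\nu\ge2^k$ and let $w$ be $2^k$-tempered. Then
\begin{itemize}
\item[(a)] $\sum_\xi\|Q_\xi u\|_w^2\sim\|u\|_w^2$;
\item[(b)] $\|(\nabla-i\xi)Q_\xi u\|_w\lesssim\nu\|Q_\xi u\|_w$;
\item[(c)] $\|\La_kQ_\xi u\|_w^2\lesssim(\nu+|\xi|)\|Q_\xi u\|_w^2$, and the two
sides are comparable if $\nu=2^k$ or $|\xi|\ge4n\nu$.
\end{itemize}
\end{lemma}

Given $g$, put $g_\xi=w_k^{-1/2}Q_\xi(w_k^{1/2}g)$. Lemma \ref{le:1} with
$w=1/w_k$ shows that, at each time and for $\nu\ge2^k$,
\begin{equation}\label{eq:source}
Q_\xi S_k^*g=S_k^*g_\xi,\quad
\sum_\xi\|g_\xi\|_2^2\lesssim\|g\|_2^2,\quad
\|Q_\xi S_k^*g\|_{1/w_k}^2\lesssim(\nu+|\xi|)\|g_\xi\|_2^2 .
\end{equation}

\begin{lemma}\label{le:2}
One has $\ca_k=S_k^*B_kS_k$ with $\|B_k(t)\|_{L^2\to L^2}\lesssim1$. Moreover,
for $\nu\ge2^k$,
$$
\|[Q_\xi,\ca_k]u\|_{1/w_k}\lesssim\frac{2^k}{\nu}(\nu+|\xi|)
\sum_{|\eta-\xi|\lesssim\nu}\|Q_\eta u\|_{w_k}.
$$
\end{lemma}

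\subsection{Keel--Tao theory and $V^2$}
We quote two known results.

\begin{proposition}[\cite{KT}]\label{pr:KT}
Let $H$ be a Hilbert space, and let $U(t):H\to L^2(\R^n)$ satisfy
$\|U(t)\|^2\le\mu$ and $\|U(t)U(s)^*\|_{L^1\to L^\infty}\le\mu|t-s|^{-n/2}$.
Then for admissible $(q,r)$,
$$
\Big\|\int U(t)^*G(t)\,dt\Big\|_H^2\lesssim\mu\|G\|^2_{L^{q'}L^{r'}} .
$$
Moreover \eqref{eq:str} holds for $A=V=0$.
\end{proposition}

Applying the last statement to each $P_ku$ gives the free estimates in the
$\ell^2$ norms. For a sequence $h=(h_j)_{j\in\Z}$ in $L^2$, let
$$
\|h\|_{V^2}^2=\sup_j\|h_j\|_2^2+
\sup_{j_0<\dots<j_N}\sum_i\|h_{j_{i+1}}-h_{j_i}\|_2^2 .
$$

\begin{proposition}[\cite{KoT}, {\cite[Corollary 2.6]{HHK}}]\label{pr:V2}
Let $2<b\le\infty$, let $E$ be a Banach space, and let $T_j:L^2\to E$ be linear
maps with $\|T_jf\|_{\ell^b_j(E)}\le\|f\|_2$. Then
$\|T_jh_j\|_{\ell^b_j(E)}\lesssim_b\|h\|_{V^2}$.
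\end{proposition}

For $b=\infty$ this is trivial. For $b<\infty$ it is the embedding
$V^2\subset U^b$ for step functions, since the bound is clear for $U^b$ atoms.

\section{Proof of Theorem \ref{th:1}}\label{sec:3}

The proof rests on two propositions. The first concerns the free flow and is
proved in Section \ref{sec:5}.

\begin{proposition}\label{pr:free}
Assume \eqref{eq:range}, and let $(q,r)$ be admissible. Then
\begin{align}
\|S_ke^{it\De}f\|&\lesssim M_k^{1/2}\|f\|_2,\label{eq:E1}\\
\|S_k\Ga G\|&\lesssim M_k^{1/2}\|G\|_{\ell^2L^{q'}L^{r'}},\label{eq:E2}\\
\|S_k\Ga S_l^*g\|&\lesssim(M_kM_l)^{1/2}\|g\|.\label{eq:E3}
\end{align}
In \eqref{eq:E3} the two weights may be unrelated, even if $k=l$.
\end{proposition}

For the second, let $\al=1$ and suppose that only finitely many of the weights
are nonzero. Let $\Ga_k$ be the retarded solution operator for
$\p_t-i\De+\sum_{m\le k}\ca_m$. The coefficients and all their spatial
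derivatives lie in $L^1L^\infty$, and each $\ca_m$ is skew-adjoint. So the
propagator is unitary on $L^2$ and uniformly bounded on every $H^s$. Since
$S_l^*$ maps $L^2_{t,x}$ into $L^1H^{-1/2}$, the operator $\Ga_kS_l^*$ is well
defined. The following is proved in Section \ref{sec:4}.

\begin{proposition}\label{pr:large}
In this situation there is $N=N(n,p,M)$ such that
$$
\|S_l\Ga_kS_k^*\|\le N(M_kM_l)^{1/2}\qquad\text{for all }l\ge k .
$$
\end{proposition}

The substitution $u(t)\to\bar u(-t)$ exchanges retarded and advanced solutions
and replaces $A(t)$ by $-A(-t)$, which satisfies the same hypotheses. Hence both
propositions also hold with $\Ga^*$ and $\Ga_k^*$ in place of $\Ga$ and
$\Ga_k$. In particular $\|S_k\Ga_kS_l^*\|\le N(M_kM_l)^{1/2}$ for $l\ge k$.

\subsection{Reduction to an operator equation}
Let $\mathcal H=\ell^2(\Z;L^2_{t,x})$, $Su=(S_ku)_k$,
$B=\operatorname{diag}(B_k)$ and $K=S\Ga S^*$. By Proposition \ref{pr:free},
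\eqref{eq:LP} and duality,
\begin{equation}\label{eq:S}
\begin{gathered}
\|Se^{it\De}f\|\lesssim M^{1/2}\|f\|_2,\qquad
\|S\Ga F\|\lesssim M^{1/2}\|F\|_{L^{\tilde q'}L^{\tilde r'}},\\
\|\Ga S^*z\|_{\ell^2L^qL^r}\lesssim M^{1/2}\|z\|,\qquad\|K\|\lesssim M .
\end{gathered}
\end{equation}
The dual of the first bound also shows that $\Ga S^*z$ is continuous in $L^2$.

Put $\tilde V=V-\frac12\dv A$, so that $\|\tilde V\|_{L^\al L^\rho}\lesssim M$.
Equation \eqref{eq:1} becomes
$$
\p_tu-i\De u+S^*BSu+\tilde Vu=F .
$$
We solve it, in Duhamel form, in the class
\begin{equation}\label{eq:class}
u\in C([0,\infty);L^2)\cap L^{2\al'}L^{2\rho'},\qquad
1_{t>0}Su\in\mathcal H .
\end{equation}
By \eqref{eq:S}, this class contains the Schwartz functions.

Let $J$ be an interval with left endpoint $t_0$ such that
\begin{equation}\label{eq:inv}
\|(1+KB1_J)^{-1}\|_{\mathcal H\to\mathcal H}\le N_0 .
\end{equation}
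First take $\tilde V=0$, and put $u_0=e^{i(t-t_0)\De}u(t_0)+\Ga(1_JF)$. The
equation on $J$ is then equivalent to
$$
u=u_0-\Ga S^*B1_Jz,\qquad(1+KB1_J)z=Su_0 .
$$
So there is a unique solution on $J$, and by \eqref{eq:S} it satisfies
\eqref{eq:main} there. In general, H\"older's inequality shows that
multiplication by $\tilde V$ maps $L^{2\al'}L^{2\rho'}$ to the dual Strichartz
space with norm at most $\|\tilde V\|_{L^\al(J)L^\rho}$. If this norm is small
in terms of $N_0$ and $M$, the same conclusion follows by contraction.

Since $\al<\infty$, we can achieve this smallness by subdividing, as in
\cite{DPV}. It therefore suffices to split $\R^+$ into at most $N_0$ intervals
such that \eqref{eq:inv} holds for all their subintervals $J$, where $N_0$
depends only on $n,\al,p,M$. The solutions on consecutive intervals are then
glued together. If $M$ is small, \eqref{eq:inv} follows from a Neumann series,
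which justifies the second remark after Theorem \ref{th:1}.

When $\al=1$ we have $\nabla A,V\in L^1L^\infty$. Uniqueness in
$C([0,\infty);L^2)$ then follows from the usual energy inequality, which is
justified by Friedrichs' commutator lemma.

\subsection{The case $\al=1$}\label{sec:32}
Since $1_JA$ satisfies the same hypotheses as $A$, it suffices to show
\begin{equation}\label{eq:inv1}
\|(1+KB)^{-1}\|\le N_1(n,p,M).
\end{equation}
By \eqref{eq:E3}, $KB$ is the norm limit of its truncations to $|k|\le L$. So we
may assume that only finitely many $M_k$ are nonzero, and we consider only these
indices. Let $\Ga_*$ be the retarded solution operator for
$\p_t-i\De+\sum_m\ca_m$. Duhamel's formula gives
$$
\Ga_*=\Ga_k-\sum_{m>k}\Ga_kS_m^*B_mS_m\Ga_*
=\Ga_k-\sum_{m>k}\Ga_*S_m^*B_mS_m\Ga_k .
$$
Put $\kappa_{kl}=(M_kM_l)^{-1/2}\|S_k\Ga_*S_l^*\|$. These two identities,
together with Proposition \ref{pr:large} and its adjoint form, give for $k\le l$
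(after increasing $N$)
\begin{equation}\label{eq:tri}
\kappa_{kl}\le N+N\sum_{m>k}M_m\kappa_{ml},\qquad
\kappa_{lk}\le N+N\sum_{m>k}M_m\kappa_{lm}.
\end{equation}
All $\kappa_{kl}$ are finite, by downward induction on $k+l$.

Let $\tau_l=\max_{k\le l}\max(\kappa_{kl},\kappa_{lk})$. Fix $l$. In
\eqref{eq:tri}, bound the terms with $m>l$ by $M_m\tau_m$, and apply the
discrete Gronwall inequality in $k$ to the remaining terms. This gives
$$
\tau_l\le N'\Big(1+\sum_{m>l}M_m\tau_m\Big),\qquad N'=Ne^{NM}.
$$
A second application of Gronwall's inequality gives $\tau_l\le N'e^{N'M}$.
Hence $K_*=S\Ga_*S^*$ has norm at most $MN'e^{N'M}$. Finally,
$K_*=K-KBK_*=K-K_*BK$ by Duhamel's formula, so $(1+KB)^{-1}=1-K_*B$. This proves
\eqref{eq:inv1}.

\subsection{The case $\al>1$}
We are now in case (i). Put $b_{k,j}=\sup_\theta a_{k,j}(\theta)$, and let
$\mathfrak m$ be the measure on $\R$ with density
$\sum_{k,j}M_k^{1-\al}b_{k,j}^\al2^{2k}1_{I_{k,j}}$. It has no atoms, and its
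mass is at most $M$. So it suffices to prove \eqref{eq:inv} whenever
$\mathfrak m(J)\le\delta$, for some $\delta=\delta(n,\al,p,M)>0$.

Let $\Pi'$ be the projection in $\mathcal H$ which restricts the $k$th
component to those $I_{k,j}$ that are contained in $J$. Let $\Pi$ restrict it
to the other $I_{k,j}$ that meet $J$. There are at most two of the latter for
each $k$. Then
$$
KB1_J=KB1_J\Pi+K\Pi'B1_J .
$$
The weights selected by $\Pi$ have total size at most $2M$ in the sense of
case (i) \emph{with $\al=1$}. The operator $\Pi KB1_J\Pi$ is the operator $KB$
for these weights and the corresponding part of $1_JA$. So \eqref{eq:inv1}
applies to it. Now use the identity $(1+XY)^{-1}=1-X(1+YX)^{-1}Y$ with
$X=KB1_J\Pi$ and $Y=\Pi$. It shows that $1+KB1_J\Pi$ has an inverse bounded in
terms of $M$.

By H\"older's inequality, the weights selected by $\Pi'$ have total size
$$
\sum_k\Big(\sum_{I_{k,j}\subset J}b_{k,j}^\al\Big)^{1/\al}
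\le M^{1/\al'}\mathfrak m(J)^{1/\al}.
$$
By \eqref{eq:E3}, $\|K\Pi'\|^2\lesssim M^{1+1/\al'}\delta^{1/\al}$. For small
$\delta$ this yields \eqref{eq:inv}, and Theorem \ref{th:1} follows.

\section{Energy estimates on frequency cubes}\label{sec:4}

In this section we prove Proposition \ref{pr:large}.

\subsection{A single cube}
We measure a wave localized to a cube of side $\nu$ with a weight of a smaller
frequency $2^m$. It is essential that the loss in \eqref{eq:cube2} is a power of
$\nu/2^m$ less than one.

\begin{lemma}\label{le:cube}
There is $C_0=C_0(n)\ge4n$ with the following property. Let $\nu=D2^m$ with
$D\ge1$, let $\xi\in\nu\Z^n$ with $|\xi|\ge C_0\nu$, and let
$\theta=\xi/|\xi|$. Suppose that $v=Q_\xi u$ solves
$$
\p_tv-i\De v+A\cdot\nabla v+\tfrac12(\dv A)v=H
$$
on $I=I_{m,j}$, where $A$ is real, smooth in $x$, and $|A|\le\nu$. Put
$\cn_I=\sup_I\|v\|_2^2+\int_I\int|v||H|$. Then
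\begin{equation}\label{eq:cube1}
|\xi|\int_I\|v\|^2_{w_m}dt\lesssim
a_{m,j}(\theta)\Big(\cn_I+D\,2^{2m}\int_I\|v\|_2^2\,dt\Big),
\end{equation}
and, if $p<\infty$,
\begin{equation}\label{eq:cube2}
|\xi|\int_I\|v\|^2_{w_m}dt\lesssim D^{1-1/p}a_{m,j}(\theta)\,\cn_I .
\end{equation}
\end{lemma}

\begin{proof}
Rescale to $m=0$ and choose coordinates $x=(x_1,x')$ with $\theta=e_1$. Write
$w=w_{0,j}$, $a=a_{0,j}(\theta)$, $\la=|\xi|$ and $\ell=\la/D$. Since $A$ is
real,
$$
\p_t|v|^2+\dv\Big(2\xi|v|^2+2\operatorname{Im}\big(\bar v(\nabla-i\xi)v\big)
+A|v|^2\Big)=2\operatorname{Re}(\bar vH).
$$
Let $\phi(x)$ be bounded, with $|\nabla\phi|\lesssim\eta$ for a $1$-tempered
function $\eta$. Multiply the identity by $\phi$ and integrate. By Lemma
\ref{le:1}(b) and $|A|\le D$,
\begin{equation}\label{eq:mult}
\la\int_I\int(\p_1\phi)|v|^2\le
CD\int_I\|v\|_\eta^2\,dt+C\|\phi\|_{L^\infty}\cn_I .
\end{equation}

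First take
$$
\phi_1(x)=\int_0^\infty e^{-s/\ell}w(x-se_1)\,ds .
$$
This function is $1$-tempered and satisfies $\p_1\phi_1=w-\phi_1/\ell$. By
\eqref{eq:dom} and \eqref{eq:bern}, $|\nabla\phi_1|\lesssim\phi_1\lesssim a$.
Thus \eqref{eq:mult} gives
\begin{equation}\label{eq:step1}
\la\int_I\|v\|_w^2\,dt\lesssim D\int_I\|v\|^2_{\phi_1}dt+a\,\cn_I ,
\end{equation}
and \eqref{eq:cube1} follows.

Now let $p<\infty$ and put $\beta(x_1)=\sup_{x'}\phi_1(x_1,x')$, which is also
$1$-tempered. By temperedness and Young's inequality in $x_1$,
$$
\|\beta\|_{L^p(\R)}\lesssim\|\phi_1\|_{L^p(\R^n)}
\le\ell^{1/p}\|w\|_{X^p_\theta}\lesssim\ell^{1/p}a .
$$
Take $\phi_2(x_1)=\int_0^\infty e^{-s/\la}\beta(x_1-s)\,ds$. Then
$\phi_2'=\beta-\phi_2/\la$, and by H\"older's inequality
$$
\phi_2\lesssim\la^{1-1/p}\ell^{1/p}a=\ell D^{1-1/p}a .
$$
Apply \eqref{eq:mult} to $\phi_2$, with $\eta=\beta+\phi_2/\la$. Since $|I|=1$,
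the terms containing $\phi_2/\la$ contribute
$O(\|\phi_2\|_{L^\infty}\cn_I)$. If $C_0$ is large, the term
$CD\int_I\|v\|_\beta^2\,dt$ is absorbed on the left. Therefore
$$
D\int_I\|v\|_{\phi_1}^2dt\le\frac\la\ell\int_I\|v\|_\beta^2\,dt
\lesssim D^{1-1/p}a\,\cn_I .
$$
Together with \eqref{eq:step1}, this proves \eqref{eq:cube2}.
\end{proof}

\subsection{Proof of Proposition \ref{pr:large}}
By density we may take $g\in C_0^\infty(\R^{1+n})$. Let $F=S_k^*g$ and
$u=\Ga_kF$. Then $u\in L^\infty H^s$ for all $s$, and $w_m\in L^1L^\infty$ for
all $m$, so all the quantities below are finite. Put $\Phi=\|g\|\,\|S_ku\|$.
Conservation of mass gives
\begin{equation}\label{eq:mass}
\sup_t\|u(t)\|_2^2\le2\Phi .
\end{equation}

We use cubes of side $\nu=R2^l$, where $R$ is a large power of two. By
\eqref{eq:bern}, $|\sum_{m\le k}A_m|\lesssim2^kM$, and this is at most $\nu$ if
$R$ is large. For $m\le l$ let $D_m=\nu/2^m\ge R$. The function
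$u_\xi=Q_\xi u$ satisfies
$$
\Big(\p_t-i\De+\sum_{m\le k}\ca_m\Big)u_\xi=H_\xi,\qquad
H_\xi=Q_\xi F-\sum_{m\le k}[Q_\xi,\ca_m]u .
$$
Define
$$
\cn_\xi=\iint|u_\xi||H_\xi|,\qquad
\cn=\sum_{|\xi|\ge C_0\nu}\cn_\xi,\qquad
T_m=\sum_\xi(\nu+|\xi|)\int\|u_\xi\|_{w_m}^2dt .
$$

We first estimate $\cn$. By Lemma \ref{le:1}(a) and (c),
$$
\sum_{|\xi|\ge C_0\nu}|\xi|\int\|u_\xi\|^2_{w_k}dt\lesssim\|S_ku\|^2 .
$$
So, by \eqref{eq:source} and the Cauchy--Schwarz inequality, the terms
$Q_\xi F$ contribute $O(\Phi)$ to $\cn$. The commutators are bounded by Lemma
\ref{le:2}. Hence
\begin{equation}\label{eq:N}
\cn\lesssim\Phi+\sum_{m\le k}D_m^{-1}T_m .
\end{equation}

Next we claim that, with $\delta=1$ in case (i) and $\delta=1/p$ in case (ii),
\begin{equation}\label{eq:T}
T_m\lesssim D_m^{1-\delta}M_m\cn+D_mM_m\Phi,\qquad m\le l .
\end{equation}
The cubes with $|\xi|<C_0\nu$ contribute
$O(\nu\|w_m\|_{L^1L^\infty}\Phi)=O(D_mM_m\Phi)$, by \eqref{eq:mass} and
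\eqref{eq:lebesgue}. For the other cubes, the energy identity gives
$\sup_t\|u_\xi\|_2^2\le2\cn_\xi$. So Lemma \ref{le:cube} applies on every
$I_{m,j}$, with $\cn_I\le3\cn_\xi$.

In case (ii), sum \eqref{eq:cube2} first in $j$, using
$\sum_ja_{m,j}(\theta)\le M_m$, and then in $\xi$. In case (i), use
\eqref{eq:cube1}. Its first term is summed in the same way. Its second term is
summed first in $\xi$, which gives at most
$D_m\sum_j\sup_\theta a_{m,j}(\theta)\cdot\sup_t\|u\|_2^2\lesssim D_mM_m\Phi$.
This proves \eqref{eq:T}.

Combining \eqref{eq:N} and \eqref{eq:T} gives
$$
\cn\lesssim(1+M)\Phi+R^{-\delta}M\cn .
$$
Choose $R=R(n,p,M)$ so large that the last term is absorbed. Then Lemma
\ref{le:1} and \eqref{eq:T} with $m=l$ give
$$
\|S_lu\|^2\lesssim T_l\lesssim R(1+M)M_l\|g\|\,\|S_ku\|\qquad(l\ge k).
$$
The case $l=k$ shows that $\|S_ku\|\lesssim R(1+M)M_k\|g\|$. Inserting this in
the general case proves the proposition.\qed

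\section{Weighted estimates for the free flow}\label{sec:5}

In this section we prove Proposition \ref{pr:free}. By scaling we may take
$k=0$. Write $w=w_0$ and $I_j=[j,j+1)$, and use cubes of side one. By Lemma
\ref{le:1},
\begin{equation}\label{eq:equiv}
\|S_0u\|^2\sim\sum_{\xi\in\Z^n}\jb\xi\int\|Q_\xi u\|_w^2\,dt .
\end{equation}
For a given $\xi$, let $\theta=\xi/|\xi|$, with $\theta=e_1$ if $\xi=0$.
Galilean invariance, applied to the kernel of $e^{i\tau\De}\tilde Q_\xi$, gives
\begin{equation}\label{eq:gal}
|e^{i\tau\De}Q_\xi f|(x+2\tau\xi)\lesssim(\omega*|Q_\xi f|)(x),\qquad
|\tau|\le1 .
\end{equation}
If $l\le0$ and $I_j\subset I_{l,j'}$, then
\begin{equation}\label{eq:ray}
\jb\xi\int_0^1w_l(j+\tau,x+2\tau\xi)\,d\tau\lesssim
\int w_{l,j'}(x+s\theta)\,ds\lesssim M_l .
\end{equation}
Here we used a change of variables if $\xi\ne0$, temperedness if $\xi=0$, and
then \eqref{eq:bern}.

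On $I_j$ we split
\begin{equation}\label{eq:split}
\Ga F(t)=e^{it\De}h_j+\Ga(1_{I_j}F)(t),\qquad
h_j=\int_{-\infty}^je^{-is\De}F(s)\,ds .
\end{equation}
We call the two terms the \emph{far} and the \emph{near} part. Note that
\begin{equation}\label{eq:var}
\|Q_\xi h\|_{V^2}^2\le2\sup_{\mathcal P}\sum_{J\in\mathcal P}
\Big\|\int_Je^{-is\De}Q_\xi F(s)\,ds\Big\|_2^2,
\end{equation}
where $\mathcal P$ runs over the finite partitions of $\R$ into intervals that
are unions of the $I_j$.

\subsection{Proof of \eqref{eq:E1}}
The estimate is the case $h_j=f$ of the following lemma.

\begin{lemma}\label{le:far}
If $u(t)=e^{it\De}h_j$ for $t\in I_j$, then
$\|S_0u\|^2\lesssim M_0\sum_\xi\|Q_\xi h\|_{V^2}^2$.
\end{lemma}

\begin{proof}
Fix $\xi$, choose coordinates with $\theta=e_1$, and let
$E=L^{2p'}_{x'}L^2_{x_1}$. By \eqref{eq:gal} and the first inequality in
\eqref{eq:ray},
$$
\jb\xi\int_{I_j}\|Q_\xi u\|_w^2\,dt\lesssim
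\int\big(\omega*|e^{ij\De}Q_\xi h_j|\big)^2(x)
\Big(\int w_{0,j}(s,x')\,ds\Big)dx .
$$
By H\"older's inequality and \eqref{eq:bern}, the right side is
$O(a_{0,j}(\theta)\|e^{ij\De}Q_\xi h_j\|_E^2)$. The sum over $j$ is therefore
$O(M_0\|T_jQ_\xi h_j\|^2_{\ell^{2\al'}(E)})$, where $T_j=e^{ij\De}\tilde Q_\xi$.

We now use unitarity in $x_1$ and the dispersive estimate in $x'$, or Young's
inequality when $j=j'$. With $E'=L^{(2p')'}_{x'}L^2_{x_1}$, this gives
$$
\|T_jT_{j'}^*\|_{E'\to E}\lesssim\jb{j-j'}^{-(n-1)/(2p)}
\le\jb{j-j'}^{-1/\al'} .
$$
The last inequality is exactly \eqref{eq:range}. By $TT^*$ and the discrete
Hardy--Littlewood--Sobolev inequality (which is not needed if $\al=1$),
$\|T_jf\|_{\ell^{2\al'}(E)}\lesssim\|f\|_2$. Since $2\al'>2$, Proposition
\ref{pr:V2} applies. Summing in $\xi$ by \eqref{eq:equiv} completes the proof.
\end{proof}

\subsection{Proof of \eqref{eq:E3}}
By duality and time reversal we may assume $l\le k=0$. Let $F=S_l^*g$, and let
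$g_\xi$ be as in \eqref{eq:source}, formed with $w_l$ and $\nu=1$. The dual of
\eqref{eq:E1} gives
$$
\Big\|\int_Je^{-is\De}S_l^*g_\xi\,ds\Big\|_2^2\lesssim M_l\|1_Jg_\xi\|^2 .
$$
By \eqref{eq:var}, $\|Q_\xi h\|^2_{V^2}\lesssim M_l\|g_\xi\|^2$. So Lemma
\ref{le:far} and \eqref{eq:source} bound the far part.

For the near part take $I=I_0$, since the other intervals are treated in the
same way. Put $\Theta(x)=\int_I|Q_\xi F|(s,x+2s\xi)\,ds$. By \eqref{eq:gal},
$|Q_\xi\Ga(1_IF)|(t,x+2t\xi)\lesssim\omega*\Theta(x)$ for $t\in I$. Apply
\eqref{eq:ray} to $w_0$. Then apply the Cauchy--Schwarz inequality in $s$,
followed by \eqref{eq:ray} for $w_l$ and by \eqref{eq:source}. We obtain
\begin{align*}
\jb\xi\int_I\|Q_\xi\Ga(1_IF)\|_w^2\,dt&\lesssim M_0\|\Theta\|_2^2
\lesssim\frac{M_0M_l}{\jb\xi}\int_I\|Q_\xi F\|_{1/w_l}^2ds\\
&\lesssim M_0M_l\|1_Ig_\xi\|^2 .
\end{align*}
Summing over $\xi$ and over the intervals proves \eqref{eq:E3}.

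\subsection{Proof of \eqref{eq:E2}}
Each cube meets boundedly many dyadic annuli, so \eqref{eq:equiv} gives
$$
\|S_0u\|^2\lesssim\int\|P_{\le0}u\|_w^2\,dt+\sum_{m>0}\|S_0P_mu\|^2 .
$$
For $u=\Ga G$, the first term is
$O(\|w\|_{L^\al L^\rho}\|\Ga G\|^2_{L^{2\al'}L^{2\rho'}})$. This is acceptable
by \eqref{eq:lebesgue}, \eqref{eq:LP} and the free Strichartz estimates. It
remains to prove
$$
\|S_0\Ga G\|^2\lesssim M_0\|G\|^2_{L^{q'}L^{r'}}
$$
when $G$ has frequency $|\xi|\sim\la\ge2$. To include $q=2$, we apply
Proposition \ref{pr:KT} to two auxiliary families of operators, one for each
part of \eqref{eq:split}.

\subsubsection*{The far part}
By Lemma \ref{le:far} and \eqref{eq:var}, it suffices to show that for any
choice of partitions $\mathcal P_\xi$,
\begin{equation}\label{eq:cubesKT}
\sum_\xi\sum_{J\in\mathcal P_\xi}
\Big\|\int_Je^{-is\De}Q_\xi G(s)\,ds\Big\|_2^2\lesssim\|G\|^2_{L^{q'}L^{r'}} .
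\end{equation}
We may assume that $G$ is supported in the union of the $I_j$ with $j$ of one
parity. For $t$ in this set define
$$
U(t)^*f=\big(1_J(t)Q_\xi e^{-it\De}f\big)_{\xi,\,J\in\mathcal P_\xi}
\in\ell^2(L^2),
$$
and put $U(t)=0$ for other $t$. Then $\|U(t)\|\le1$. Also, $U(t)U(s)^*$ is the
sum of $Q_\xi^2e^{i(t-s)\De}$ over those $\xi$ for which $t$ and $s$ lie in the
same member of $\mathcal P_\xi$.

If $t$ and $s$ lie in the same $I_j$, this sum is $e^{i(t-s)\De}$. Otherwise
$\tau=t-s$ satisfies $|\tau|\ge1$, and the kernel of $Q_\xi^2e^{i\tau\De}$ is
$$
O\big(|\tau|^{-n/2}\jb{x/\tau-2\xi}^{-n-1}\big).
$$
For $\xi=0$ this follows from the explicit free kernel, because the product of
$e^{i|y|^2/4\tau}$ and a fixed Schwartz function stays bounded in the Schwartz
class. The general case follows by Galilean invariance. The sum of these bounds
over $\xi$ is $O(|\tau|^{-n/2})$. So Proposition \ref{pr:KT} applies, and it
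gives \eqref{eq:cubesKT}.

\subsubsection*{The near part}
Since $q'\le2$, we have
$\sum_j\|1_{I_j}G\|^2_{L^{q'}L^{r'}}\le\|G\|^2_{L^{q'}L^{r'}}$. So it suffices
to consider one interval, say $I=I_0$, on which $w$ does not depend on time. By
monotone convergence we may assume $A^*_{0,0}\in L^1$. The next lemma is proved
in the Appendix.

\begin{lemma}\label{le:born}
For $0\le s<t\le1$, the operator
$\mathcal D=\int_s^te^{i(t-\sigma)\De}we^{i(\sigma-s)\De}d\sigma$ satisfies
$\|\nabla\mathcal D\|_{L^1\to L^\infty}\lesssim M_0|t-s|^{-n/2}$.
\end{lemma}

Let $\tilde P$ be a smooth self-adjoint cutoff to $|\xi|\sim\la$ with
$\tilde PG=G$. Put
$$
\Omega=\la^{1/2}w^{1/2}\tilde P,\qquad
\cg(s,t)=\int_s^te^{-i\sigma\De}\Omega^*\Omega\,e^{i\sigma\De}d\sigma .
$$
By Lemma \ref{le:1}, $\|\Omega u\|_2\sim\|S_0\tilde Pu\|_2$. Thus \eqref{eq:E1}
gives $0\le\cg(0,1)\le\mu$ with $\mu=CM_0$. For $t\in I$ define
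$$
U(t)^*f=\Big(1_{\sigma>t}\,\Omega e^{i(\sigma-t)\De}f,\ \
1_{\sigma<t}\,\Omega e^{i(\sigma-t)\De}f,\ \
(\mu-\cg(0,1))^{1/2}e^{-it\De}f\Big),
$$
an element of $L^2(I\times\R^n)\oplus L^2(I\times\R^n)\oplus L^2(\R^n)$. Put
$U(t)=0$ for $t\notin I$. For $s\le t$ in $I$,
\begin{align*}
U(t)U(s)^*&=e^{it\De}\big(\cg(t,1)+\cg(0,s)+\mu-\cg(0,1)\big)e^{-is\De}\\
&=e^{it\De}\big(\mu-\cg(s,t)\big)e^{-is\De}
=\mu e^{i(t-s)\De}-\la\tilde P\mathcal D\tilde P .
\end{align*}
In particular $\|U(t)\|^2=\mu$. The operator $\la\tilde P$ is $\nabla$ followed
by convolution with a vector valued kernel of $L^1$ norm $O(1)$. So Lemma
\ref{le:born} gives
$\|U(t)U(s)^*\|_{L^1\to L^\infty}\lesssim M_0|t-s|^{-n/2}$.

The first component of $\int U(t)^*G(t)\,dt$ is $\Omega\Ga(1_IG)$. Proposition
\ref{pr:KT} therefore gives
$$
\int_I\|S_0\Ga(1_IG)\|_2^2\,dt\lesssim M_0\|1_IG\|_{L^{q'}L^{r'}}^2 .
$$
This completes the proof of \eqref{eq:E2}, and of Proposition
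\ref{pr:free}.\qed

\section{Proof of Theorem \ref{th:2}}\label{sec:6}

Counterexamples built from bound states appear in \cite{DPV} for scalar
potentials and in \cite{FG} for magnetic ones. Here we use a weak vector
potential which travels with a fast wave and acts on it as a transversal well.

Let $W\ne0$ be a real Schwartz function on $\R^{n-1}$ with Fourier support in
$1\le|\xi'|\le2$. Since $\int W=0$, it is negative somewhere. After multiplying
$W$ by a large constant, $-\De_{x'}+W$ has a negative eigenvalue $E$ with a
Schwartz eigenfunction $\Psi$. If $n-1\le2$, the same holds for all small
multiples of $W$, by Simon's theorem on weak coupling with $\int W=0$
\cite{Si}.

Let $g$ be a real Schwartz function on $\R$ with $g(0)=1$ and Fourier support in
$[-1,1]$. Let $h,\tilde h\in C_0^\infty((0,1))$ be real, with $h\ne0$ and
$\tilde h=1$ on the support of $h$. For $T\ge1$ and $\la\ge L\ge T^2$, put
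$y=x_1-2\la t$ and $\zeta(y)=T^{-1/4}e^{-y^2/T}$, and define
\begin{align*}
A&=\la^{-1}\tilde h(t/T)\,g(y/L)\,W(x')\,e_1,\\
\psi&=h(t/T)\,e^{i(\la x_1-\la^2t-Et)}\,\zeta(y)\,\Psi(x').
\end{align*}
By the eigenvalue equation, $|\mathcal L\psi|$ is the modulus of
$$
\Big(T^{-1}h'\zeta-ih\zeta''+ih\,(g(y/L)-1)W\zeta
+\la^{-1}h\,g(y/L)W\zeta'\Big)\Psi ,
$$
where $h$ and $h'$ are evaluated at $t/T$. Each term is $O(1/T)$ in $L^2_x$.
Hence, for admissible $(q,r)$,
\begin{equation}\label{eq:blow}
\|\mathcal L\psi\|_{L^1L^2}\lesssim1,\qquad
\|\psi\|_{L^qL^r}\sim T^{\frac1q-\frac12(\frac12-\frac1r)}
=T^{\frac{n-1}2(\frac12-\frac1r)} .
\end{equation}
Thus the ratio in the definition of a bad potential tends to infinity with $T$
when $r>2$, uniformly in $\la$ and $L$.

We now estimate $A$. If $\p^\gamma_{t,x}$ contains $\gamma_0$ time derivatives,
then
\begin{equation}\label{eq:Anorm}
\|\p_{t,x}^\gamma A\|_{L^\beta L^\sigma}\lesssim_\gamma
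(\la/L)^{\gamma_0}\,T^{1/\beta}L^{1/\sigma}\la^{-1}.
\end{equation}
Next let $k\ge1$ be such that $\la\le2^{2k}L$, and regard $A$ as a single piece
$A_k$. During the time $I_{k,j}$ the potential moves by at most $2L$. So
$A^*_{k,j}$ is bounded by a translate of the $1$-tempered function
$C\la^{-1}\jb{x_1/L}^{-2}\jb{x'}^{-n}$, whose $L^1$ norm is $O(L/\la)$. As in
\eqref{eq:bern}, all the $X^p_\theta$ norms of this function are $O(L/\la)$.
Only $O(2^{2k}T)$ values of $j$ occur, so
\begin{equation}\label{eq:AZ}
\|A\|_{Z^{\al,p}}\lesssim2^{k(\frac2\al+\frac{n-1}p)}\,T^{1/\al}\,L/\la .
\end{equation}

For (a) and (d), fix $T$, take $L=T^2$ and $\la=2^{2k}L$, and let
$k\to\infty$. The relevant norms tend to zero, by \eqref{eq:AZ} and
\eqref{eq:Anorm}. For (b) and (c), take $k=1$ and $\la=L\to\infty$. Then the
norms in (c) and the $L^1L^2$ norm tend to zero. The remaining norms in (b) are
bounded uniformly in $T$ and $\la$, and they scale linearly with $W$.

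Finally, take $T=1,2,\dots$, and choose the other parameters so that the norms
which tend to zero are less than $2^{-T}\ve$. Translate these potentials by
integer times so that their supports are separated, and add them. The
$Z^{\infty,p}$ and $L^\infty L^1$ bounds in (b) are unaffected by this
summation. The sum has the required property, and it is bad by
\eqref{eq:blow}.\qed

\section{Appendix}

\subsection{Proof of Lemma \ref{le:1}}
Rescale to $\nu=1$, so that $w$ and $1/w$ are $1$-tempered. Convolution with a
rapidly decreasing kernel is then bounded in the norm $\|\cdot\|_w$, by
Minkowski's inequality. Apply this to $(\nabla-i\xi)\tilde Q_\xi$ to get (b).
Apply it to $\La_k^{\pm1}\tilde Q_\xi$ to get the equivalence in (c).

The numbers $Q_\xi u(x)$, $\xi\in\Z^n$, are Fourier coefficients of the
periodization of $y\mapsto\check\chi(y)u(x-y)$. By Parseval's identity and the
Cauchy--Schwarz inequality,
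$$
\sum_\xi|Q_\xi u(x)|^2\lesssim\int\jb y^{-6n}|u(x-y)|^2dy .
$$
Integrating against $w$ gives the upper bound in (a). The lower bound follows
from $\langle u,v\rangle=\sum_\xi\langle Q_\xi u,Q_\xi v\rangle$ and the upper
bound for the weight $1/w$.

For the general upper bound in (c), split $Q_\xi u$ into cubes of side $2^k$.
Their centers $\eta$ satisfy $2^k+|\eta|\lesssim\nu+|\xi|$, so the bound follows
from (a) and the case $\nu=2^k$.\qed

\subsection{Proof of Lemma \ref{le:2}}
For the first statement take $k=0$ and $\nu=1$. By the Fourier support of $A_0$,
\eqref{eq:dom} and Lemma \ref{le:1},
\begin{align*}
|\langle\ca_0u,v\rangle|
&\le\sum_{|\xi-\eta|\lesssim1}|\langle\ca_0Q_\xi^2u,Q_\eta^2v\rangle|\\
&\lesssim\sum_{|\xi-\eta|\lesssim1}\jb\xi\|Q_\xi u\|_{w_0}\|Q_\eta v\|_{w_0}
\lesssim\|S_0u\|_2\|S_0v\|_2 .
\end{align*}
This defines a bounded operator $B_0(t)$ on the closure of the range of $S_0$.
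We extend it by zero on the orthogonal complement.

For the second statement take $\nu=1$. By Fourier supports, we may replace $u$
by $\tilde u=\sum_{|\eta-\xi|\lesssim1}Q_\eta^2u$. By \eqref{eq:dom},
$$
|A_k(x)-A_k(x-y)|+|\dv A_k(x-y)|\lesssim2^k\jb y^{4n+1}w_k(x).
$$
Writing the commutator in terms of the kernel of $Q_\xi$, we get
$$
|[Q_\xi,\ca_k]\tilde u|\lesssim
2^kw_k\cdot\big(\jb\cdot^{-6n}*(|\nabla\tilde u|+|\tilde u|)\big).
$$
The claim now follows from Lemma \ref{le:1}(b).\qed

\subsection{Proof of Lemma \ref{le:born}}
Let $\mathsf k_t(x)=(4\pi it)^{-n/2}e^{i|x|^2/4t}$ be the free kernel. For
$s<\sigma<t$ put
$$
\tau=\frac{(t-\sigma)(\sigma-s)}{t-s}\in(0,1),\qquad
z_\sigma=y+\frac{\sigma-s}{t-s}(x-y).
$$
Completing the square gives
$\mathsf k_{t-\sigma}(x-z)\mathsf k_{\sigma-s}(z-y)
=\mathsf k_{t-s}(x-y)\mathsf k_\tau(z_\sigma-z)$. Hence $\mathcal D$ has the
kernel
$$
\mathcal D(x,y)=\mathsf k_{t-s}(x-y)\int_s^t(e^{i\tau\De}w)(z_\sigma)\,d\sigma .
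$$

For $|\gamma|\le n+1$ and $|\tau|\le1$, the functions
$x^\gamma e^{i\tau\De}\omega=e^{i\tau\De}(x-2i\tau\nabla)^\gamma\omega$ are
bounded in every Sobolev space. By the Sobolev embedding,
$|e^{i\tau\De}\omega|+|\nabla e^{i\tau\De}\omega|\lesssim\jb x^{-n-1}$. Since
$w=\omega*A^*_{0,0}$ and $\jb\cdot^{-n-1}\lesssim\jb\cdot^{-n-1}*\omega$,
$$
|e^{i\tau\De}w|+|\nabla e^{i\tau\De}w|\lesssim\tilde w:=\jb\cdot^{-n-1}*w .
$$
By \eqref{eq:bern}, $\tilde w$ and its integrals over all lines are $O(M_0)$.
Differentiating the kernel, we obtain
$$
|\nabla_x\mathcal D(x,y)|\lesssim|t-s|^{-n/2}\Big(\frac{|x-y|}{t-s}+1\Big)
\int_s^t\tilde w(z_\sigma)\,d\sigma\lesssim M_0|t-s|^{-n/2},
$$
because $z_\sigma$ moves along a line with speed $|x-y|/(t-s)$.\qed

\end{document}
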